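# Hölder continuity of the slope across facets for the $(1,p)$-Laplacian and a fourth-order crystal surface model

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge2$, be a bounded Lipschitz domain with outer normal $\nu$. Fix $p>1$, $a,\beta>0$ and $q\ge0$, and put
$$F(\xi)=\beta|\xi|+\frac{|\xi|^p}{p},\qquad D(\xi)=I-\frac{q\,\xi\otimes\xi}{|\xi|(1+q|\xi|)},\quad D(0)=I,\qquad \bar p=\frac{2p}{p+1}.$$
The map $D$ is the Margetis–Kohn mobility. It is Lipschitz, and $(1+q|\xi|)^{-1}I\le D(\xi)\le I$. We study the stationary crystal surface problem
$$-\operatorname{div}(D(\nabla u)\nabla v)+au=f,\qquad -\operatorname{div}\sigma=v,\qquad \sigma\in\partial F(\nabla u),\tag{1}$$
with $D(\nabla u)\nabla v\cdot\nu=\sigma\cdot\nu=0$ on $\partial\Omega$. As in [X], a weak solution has $u\in W^{1,p}(\Omega)$ and $v\in W^{1,\bar p}(\Omega)$. We test both equations with functions in $C^1(\overline\Omega)$. The second equation is the $(1,p)$-Laplace equation
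$$-\beta\Delta_1u-\Delta_pu=g,\quad\text{meaning}\quad -\operatorname{div}\sigma=g,\quad\sigma\in\partial F(\nabla u)\ \text{a.e.}\tag{2}$$

**Known results.** Xu [X] proved that (1) has a weak solution if $N=2$, $1<p\le2$ and $f\in W^{1,p}\cap L^\infty$. He showed that this solution has $\nabla u\in L^\infty$ if moreover $p>4/3$ and $\partial\Omega\in C^{1,1}$. Price and Xu [PX] later constructed weak solutions of the planar evolution problem.

For (2) with $g\in L^m$, $m>N$, interior Lipschitz bounds are due to Beck–Mingione [BM] and Tsubouchi [Ts1]. Interior $C^1$ regularity was proved by Giga–Tsubouchi [GT] for convex solutions and by Tsubouchi [Ts2] in general. This also gives $u\in C^1(\Omega)$ for (1) in the plane. The estimates in [Ts2] deteriorate near the facet $\{\nabla u=0\}$. Whether solutions of (2) are $C^{1,\alpha}$ is posed as an open problem in [Ts1, §1.2]. To our knowledge it has remained open, even for $g=0$.

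**New results.** We solve this problem in all dimensions, up to the boundary for Neumann conditions, and apply the result to (1).

**Theorem A.** *Let $N\ge2$ and $p>\frac{3N}{N+4}$. In the plane this allows every $p>1$.*

1. *For every $f\in (W^{1,\bar p}(\Omega))^*$, problem (1) has a weak solution.*
2. *Let $N=2$ and $\partial\Omega\in C^{1,\kappa}$, $0<\kappa<1$. Then every weak solution has $u\in C^{1,\alpha}(\overline\Omega)$, with $\alpha=\alpha(p,\kappa)>0$. If $f\in L^m$ with $m>2$, then also $v\in C^{1,\alpha'}(\overline\Omega)$ for some $\alpha'>0$.*
3. *Let $N\ge3$, $\partial\Omega\in C^{1,\kappa}$ and $f\in L^m$ with $m>N$. Then there is a weak solution with $u,v\in C^{1,\alpha}(\overline\Omega)$ for some $\alpha>0$.*

**Theorem B.** *Let $N\ge2$, $1<p<\infty$ and $g\in L^m(\Omega)$ with $m>N$. Every solution $u\in W^{1,p}(\Omega)$ of (2) belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$, with $\alpha=\alpha(N,p,m)>0$. If $\partial\Omega\in C^{1,\kappa}$ and $\sigma\cdot\nu=0$ on $\partial\Omega$, then $u\in C^{1,\alpha}(\overline\Omega)$, with $\alpha=\alpha(N,p,m,\kappa)>0$.*

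In the plane, Theorem A removes both of Xu's restrictions on $p$ and admits every $f\in L^{2p/(2p-1)}$. It also weakens the boundary assumption, and it replaces a bounded gradient for one solution by a Hölder continuous gradient for all solutions.

Our exponents come from compactness arguments and are not explicit. In Theorem B one cannot exceed $\alpha=1/(p-1)$, as the radial solution with $\sigma=\beta x/|x|^N$ shows near $|x|=1$. We do not claim that $3N/(N+4)$ is optimal for $N\ge3$.

**Method.** Where $|\nabla u|\approx\mu\ll1$, the ellipticity ratio of (2) is about $\delta^{-2}$, with $\delta=\mu^{(p-1)/2}$. Two facts compensate for this. The linearized equation is uniformly elliptic on the graph of $u/(\mu\delta)$. Also, the level sets minimize perimeter up to a factor $1+\delta^2$, so once they are flat they keep flattening until their flatness is of order $\delta$. Stretching the normal variable by $1/\delta$ then gives an equation with a nondegenerate limit.

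We borrow the degenerate/nondegenerate alternative from the theory of the $p$-Laplacian (Ural'ceva, Uhlenbeck, DiBenedetto) and harmonic approximation from De Giorgi and Tamanini. The use of a Sobolev inequality on the graph goes back to Bombieri–De Giorgi–Miranda. Savin's theorem is used in the nondegenerate case, as by Colombo–Figalli [CF].

## 2. Quoted results

Besides classical elliptic theory and basic facts on sets of finite perimeter [M], we use the following results.

**(T1)** [Ts1, Ts2] Local minimizers of $\int F(\nabla u)$, equivalently solutions of (2) with $g=0$, are $C^1$ and satisfy
$$\sup_{B_{r/2}}|\nabla u|^p\le Cr^{-N}\int_{B_r}(1+|\nabla u|^p).$$
By classical theory they are therefore smooth on the open set $\{\nabla u\ne0\}$.

**(T2)** [S, Theorem 1.1] Let $A(\xi)$ be symmetric for $|\xi-\xi_0|\le\frac12$, with $A\ge\Lambda^{-1}I$ and $\|A\|_{C^3}\le\Lambda$. Let $w\in C^1(B_1)$ be a classical solution of $\operatorname{tr}(A(\nabla w)\nabla^2w)=0$ on $\{|\nabla w-\xi_0|<\frac12\}$. If $\operatorname{osc}_{B_1}(w-\xi_0\cdot x)\le\varepsilon(N,\Lambda)$, then $w\in C^2(B_{1/2})$ and $|\nabla^2w|\le1$ there.

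To obtain this form, multiply the equation by a cutoff in the gradient variable. The resulting equation holds in the viscosity sense in all of $B_1$.

**(T3)** [MS] Let $\Gamma\subset\mathbb R^{N+1}$ be a smooth hypersurface with mean curvature $H$. Every compactly supported Lipschitz function $\varphi\ge0$ on $\Gamma$ satisfies
$$\|\varphi\|_{L^{N/(N-1)}(\Gamma)}\le C(N)\int_\Gamma(|\nabla_\Gamma\varphi|+|H|\varphi).$$

**(T4)** Let $E$ minimize perimeter in all of $\mathbb R^N$ and have nonempty boundary. If $E$ contains, or is contained in, a half-space, then $E$ is a half-space [G, Chapter 17]. The regular part of $\partial E$ is analytic, has full $\mathcal H^{N-1}$ measure, and is connected [G, BG]. Hence $E$ is also a half-space if $\partial E$ contains a hyperplane.

**(T5)** [KZ] Let $A(x)$ be symmetric, uniformly positive definite and Hölder continuous on a ball. Let $u\in W^{1,p}$ solve
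$$\operatorname{div}\big((A\nabla u\cdot\nabla u)^{(p-2)/2}A\nabla u\big)=\operatorname{div}V.$$
If $p<\rho<\infty$, $u\in L^\rho$ and $V\in L^{\rho/(p-1)}$, then $\nabla u\in L^\rho_{\rm loc}$. The bound depends on $u$ and $V$ only through their norms in these three spaces.

## 3. Level sets

In Sections 3–5, a *solution* solves (2) with $g=0$. Multiplying $u$ by a constant, we take $\beta=1$. The scaling $u(rx)/r$ preserves solutions and their slopes. We write
$$s=|\nabla u|,\qquad n=\frac{\nabla u}{s},\qquad\gamma=\frac{p-1}2,\qquad E_t=\{u>t\},\qquad \Sigma_t=\{u=t,\ s>0\}.$$
The smooth hypersurface $\Sigma_t$ lies in the reduced boundary $\partial^*E_t$, whose inner normal we also denote by $n$. We write $x=(x',x_N)$, and $B'_r$ for balls in $\mathbb R^{N-1}$.

**Lemma 1.** *Let $u$ be a solution with $s\le1$, and let $E=E_t$.*

*(a) If $K$ is compact, $s^{p-1}\le\omega$ near $K$, and $G=E$ outside $K$, then $P(E;K)\le(1+\omega)P(G;K)$.*

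*(b) If $B_{2r}(x)$ lies in the domain, then $P(E;B_r(x))\le Cr^{N-1}$. If also $x\in\partial E$, then $B_r(x)\cap E$ and $B_r(x)\setminus E$ both have measure at least $cr^N$.*

*Proof.* Put $u_\tau=\min\{1,(u-t)_+/\tau\}$. Since $\sigma\cdot\nabla u\ge s$, every test function $\zeta\ge0$ satisfies $\int\zeta|\nabla u_\tau|\le-\int u_\tau\sigma\cdot\nabla\zeta$. Letting $\tau\to0$ gives
$$\int\zeta\,d|\nabla 1_E|\le-\int_E\sigma\cdot\nabla\zeta .$$
As $|\sigma|\le1+s^{p-1}\le2$, the perimeter bound follows.

Now let $\zeta=1$ near $K$, with support close to $K$. On the right we may replace $E$ by $G$. Mollifying the divergence-free field $\sigma$ bounds the resulting integral by $(1+\omega)\int\zeta\,d|\nabla1_G|$. Letting $\zeta\downarrow1_K$ proves (a).

For $x\in\partial E$, the function $V(r)=|E\cap B_r(x)|$ is positive because $E$ is open. Comparison with $E\setminus B_r(x)$ and the isoperimetric inequality give $V^{1-1/N}\le CV'$, so $V\ge cr^N$. For $t'>t$, the point $x$ is interior to the complement of $E_{t'}$, and the same argument gives $|B_r(x)\setminus E_{t'}|\ge cr^N$. Let $t'\downarrow t$. ∎

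Lemma 1 and the standard compactness argument for almost minimizers [M, Chapter 21] have the following consequence. Suppose the domains of solutions $u_j$ exhaust $\mathbb R^N$ and $\sup s_j\to0$. Then any sequence of their superlevel sets subconverges in $L^1_{\rm loc}$ to a perimeter minimizer in $\mathbb R^N$, and the boundaries converge locally in the Hausdorff sense.

**Lemma 2.** *Let $\mathcal C=B_1'\times(-4h,4h)$ with $0<h\le1$. Let $u$ be a solution in $\mathcal C$ with $s^{p-1}\le\omega$, where $0<\omega\le h^2$. Suppose $E=E_t$ satisfies $\{x_N>h\}\subset E\subset\{x_N\ge-h\}$ in $\mathcal C$.*

*(a) We have $\int_{\partial^*E\cap\{|x'|<3/4\}}|n-e_N|^2\le Ch^2$.*

*(b) Let $\varepsilon>0$. If $h$ and $\omega/h^2$ are small enough, there is a harmonic $Y:B'_{3/4}\to[-1,1]$ with $|x_N-hY(x')|\le\varepsilon h$ on $\partial E\cap\{|x'|\le\frac14\}$.*

*Proof.* *Step 1: cutting off caps.* Let $\phi\ge-3$ be smooth on $\overline{B_1'}$, with $\phi>1$ on $\partial B'_1$. Constants in this step depend on $\phi$. For $k\ge0$ set
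$$\mathcal C_k=\mathcal C\cap\{x_N>h(\phi+k)\},\qquad S_k=\{x':(x',h(\phi(x')+k))\in\mathcal C\setminus E\},\qquad b(k)=|S_k|.$$
Then $S_k\Subset B_1'$, and $b(k)=0$ for $k>4$. For a.e. $k$, comparison with $E\cup\mathcal C_k$ and the divergence theorem give, respectively,
$$P(E;\mathcal C_k)\le(1+Ch^2)b(k),\qquad\int_{\partial^*E\cap\mathcal C_k}n_N=b(k).$$
Hence
$$\int_{\partial^*E\cap\mathcal C_k}|n-e_N|^2\le Ch^2b(k).\tag{3}$$
Taking $\phi=-3$ on $B'_{3/4}$ and $k<1$ proves (a), and also $P(E;\{|x'|<\frac34\})\le C$.

Next we slice in the coordinates $(x',x_N/h-\phi(x'))$. By (3) and Cauchy–Schwarz,
$$\int_k^\infty P(S_\tau)\,d\tau=\frac1h\int_{\partial^*E\cap\mathcal C_k}|n'+hn_N\nabla\phi|\le Cb(k).$$
Since $b$ is bounded, the isoperimetric inequality in $\mathbb R^{N-1}$ gives $P(S_\tau)\ge cb(\tau)^\theta$ with $\theta=1-1/N$. Thus $I(k)=\int_k^\infty b^\theta$ satisfies $-I'\ge cI^\theta$, and so vanishes for $k\ge CI(0)^{1-\theta}$. By Hölder's inequality and Lemma 1(b),
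$$\mathcal C_k\subset E\qquad\text{for }k\ge C\big(|\mathcal C_0\setminus E|/h\big)^{\theta(1-\theta)}.\tag{4}$$
The same argument applies to the complement of $E$, with $x_N$ replaced by $-x_N$.

*Step 2: proof of (b).* Consider any sequence with $h\to0$ and $\omega/h^2\to0$. It suffices to prove the conclusion along a subsequence. Define
$$Y_h(x')=h^{-1}\big|\{x_N\in(-h,h):(x',x_N)\notin E\}\big|-1 .$$
By (a), $Y_h$ is bounded in $BV(B'_{3/4})$, so we may assume $Y_h\to Y$ in $L^1(B'_{3/4})$. The set of $x'\in B'_{3/4}$ over which the vertical slice of $E$ is not, up to a null set, an interval $(y,4h)$ has measure at most $\int(n_N)_-\le Ch^2$. So over $B'_{3/4}$ the sets $E$, stretched vertically by $1/h$, converge in $L^1$ to the epigraph of $Y$.

Let $\zeta\in C_c^\infty(B'_{3/4})$. Compare $E$ with its image under $x\mapsto x+\tau\zeta(x')e_N$, where $\tau=\pm\sqrt\omega=o(h)$. The area factor of this map is
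$$|n-\tau n_N\nabla\zeta|\le1-\tau n_N\,n'\cdot\nabla\zeta+\tfrac12\tau^2|\nabla\zeta|^2.$$
Lemma 1(a) therefore gives $|\int_{\partial^*E}n_N\,n'\cdot\nabla\zeta|\le C\sqrt\omega$. Together with (a), this yields
$$\Big|\int Y_h\Delta\zeta\Big|=\frac1h\Big|\int_{\partial^*E}n'\cdot\nabla\zeta\Big|\le C\,\frac{\sqrt\omega+h^2}h\to0 .$$
Thus $Y$ is harmonic.

Given $|z'|\le\frac14$, take $\phi=Y(z')+\varepsilon/3+L|x'-z'|^2$. Choose $L$ so large that $\phi\ge Y$ on $B'_{3/4}$ and $\phi>1$ outside $B'_{1/2}$. Then $|\mathcal C_0\setminus E|/h\to0$, so (4) gives $\mathcal C_{\varepsilon/3}\subset E$ eventually. A finite covering gives $x_N\le h(Y+\varepsilon)$ on $\partial E\cap\{|x'|\le\frac14\}$. The lower bound is symmetric. ∎

We call $E$ *$h$-flat in $B_r(x)$*, in the direction of a unit vector $e$, if
$$\{y:(y-x)\cdot e>hr\}\subset E\subset\{y:(y-x)\cdot e\ge-hr\}\qquad\text{in }B_r(x).$$
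Considering the points $x\pm\frac r2\frac{e-e'}{|e-e'|}$ shows that
$$\text{two nested sets that are $h$-flat in the same ball, in directions $e,e'$, have }|e-e'|\le4h.\tag{5}$$

**Lemma 3.** *There are $\varepsilon_0,\lambda\in(0,\frac18)$, depending only on $N,p$, with the following property. Let $x\in\partial E_t$, and let $E_t$ be $h$-flat in $B_r(x)$ with $0<h\le\varepsilon_0$. Suppose $s^\gamma\le\varepsilon_0h$ at all points of $B_r(x)$ at distance less than $5hr$ from $\partial E_t\cap B_r(x)$. Then $E_t$ is $h/2$-flat in $B_{\lambda r}(x)$.*

*Proof.* Take $x=0$, $r=2$, $e=e_N$, and apply Lemma 2(b) with $2h$ in place of $h$. Then $|Y(0)|\le\varepsilon$. By Taylor's formula, on $\partial E_t\cap\{|y'|\le2\lambda\}$ we have
$$|y_N-2h\nabla Y(0)\cdot y'|\le2h(2\varepsilon+C\lambda^2).$$
Choose $\lambda$ and then $\varepsilon$ so that the right side is at most $h\lambda$. Finally choose $\varepsilon_0$ so that Lemma 2(b) applies. ∎

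## 4. Points of almost maximal slope

For $\mu>0$, put $\delta=\mu^\gamma$ and
$$Q_r^\mu(z)=\{x\in B_r(z):|u(x)-u(z)|<\mu\delta r\}.$$
These sets increase with $r$ and $\mu$. For fixed $\mu$ they are the balls of a metric. Integrating along segments from $z$ shows that
$$\text{if }s\le\mu\le1\text{ on }Q^\mu_r(z),\text{ then }B_{\delta r}(z)\subset Q_r^\mu(z).\tag{6}$$

An *extremal sequence* consists of solutions $u_j$ on $B_{2R_j}$ and numbers $\mu_j>0$ such that
$$R_j\to\infty,\quad u_j(0)=0,\quad\sup s_j\to0,\quad s_j\le\mu_j\text{ on }Q_{R_j}^{\mu_j}(0),\quad s_j(0)/\mu_j\to1.$$
In particular $\delta_j\to0$. We drop the index $j$, always take it large, and write $Q_T=Q_T^\mu(0)$. Where $s>0$, define
$$\xi^\top=\xi-(\xi\cdot n)n,\qquad|\xi|_\delta^2=|\xi^\top|^2+\delta^2(\xi\cdot n)^2,\qquad|\nabla n|^2_\delta=\sum_k|\nabla n_k|_\delta^2 .$$

**Lemma 4.** *For an extremal sequence there are numbers $\eta\to0$ and smooth functions $\chi:Q_R\to[0,1]$, vanishing where $s\le(1-\sqrt\eta)\mu$, such that for every fixed $T$*
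$$\frac1\delta\int_{Q_T}\big(|\nabla\chi|_\delta^2+|\nabla\chi|_\delta+\chi|\nabla n|_\delta\big)\to0,\qquad\int_{Q_T}\big(\chi+|\operatorname{div}(\chi n)|\big)\to0.\tag{7}$$
*Moreover,*
$$\int_{\Sigma_t\cap B_2}\chi\ge c>0\qquad\text{for all }|t|<\mu\delta.\tag{8}$$

*Proof.* Put $\psi=1-s/\mu$, so that $\psi\ge0$ on $Q_R$. Choose $\eta\to0$ with $\psi(0)<\eta/2$. The coarea formula and Lemma 1(b) give
$$|Q_T\cap\{\psi\le\tfrac12\}|\le C_T\delta.\tag{9}$$

*Step 1: the equation for $\psi$.* Let
$$A=\mu\nabla^2F(\nabla u)=\frac{\mu(1+s^{p-1})}s(I-n\otimes n)+(p-1)\mu s^{p-2}\,n\otimes n.$$
On $Q_R\cap\{\psi\le\frac12\}$, the form $A\xi\cdot\xi$ is comparable to $|\xi|_\delta^2$, with constants depending only on $p$. Differentiating the equation gives $\operatorname{div}(A\nabla\partial_ku)=0$. Since $\nabla s=\sum n_k\nabla\partial_ku$ and $\sum n_k\nabla n_k=0$, it follows that
$$-\operatorname{div}(A\nabla\psi)=(1-\psi)\sum_kA\nabla n_k\cdot\nabla n_k\ge0.\tag{10}$$

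*Step 2: De Giorgi iteration on a graph.* Let $\Gamma$ be the graph of $U=u/(\mu\delta)$ over $Q_R\cap\{\psi<\frac12\}$. There $S=|\nabla U|=(1-\psi)/\delta$ is comparable to $1/\delta$. So the area element of $\Gamma$ is comparable to $dx/\delta$, and $|\nabla_\Gamma\varphi|$ is comparable to $|\nabla\varphi|_\delta$.

The equation $\operatorname{div}((1+s^{p-1})n)=0$ gives $|\operatorname{div}n|\le C\delta^2|\partial_n\psi|$. Hence the mean curvature of $\Gamma$ satisfies
$$|H|=\Big|\frac{S\operatorname{div}n}{(1+S^2)^{1/2}}+\frac{\partial_nS}{(1+S^2)^{3/2}}\Big|\le C\delta^2|\partial_n\psi|\le C|\nabla\psi|_\delta.\tag{11}$$

Set
$$\rho_i=\tfrac12(1+2^{-i}),\qquad\varphi_i=(\eta\rho_i-\psi)_+,\qquad V_i=\delta^{-1}|Q_{\rho_i}\cap\{\varphi_i>0\}|.$$
Take cutoffs $\zeta_i$, built from functions of $(x,U)$, that equal $1$ on $Q_{\rho_{i+1}}$ and have compact support in $Q_{\rho_i}$. Since $|\nabla U|_\delta\le1$, we can arrange $|\nabla\zeta_i|_\delta\le C2^i$. Testing (10) with $\zeta_i^2\varphi_i$ gives
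$$\delta^{-1}\int\zeta_i^2|\nabla\varphi_i|_\delta^2\le C4^i\eta^2V_i.$$
By (11), $|H|\varphi_i\le C|\nabla\varphi_i|_\delta$. Applying (T3) to $\zeta_i\varphi_i$ therefore yields
$$2^{-i-2}\eta\,V_{i+1}^{1-1/N}\le\frac C\delta\int\big(\zeta_i|\nabla\varphi_i|_\delta+\varphi_i|\nabla\zeta_i|_\delta\big)\le C2^i\eta V_i.$$
If $V_0$ were smaller than a constant $c(N,p)$, this recursion would force $V_i\to0$. That is impossible, because $\psi<\eta/2$ near $0$. Hence
$$|Q_1\cap\{\psi<\eta\}|\ge c\delta.\tag{12}$$

*Step 3: a logarithmic cutoff.* Let $\vartheta(\psi)=\big(\frac1{\psi+\eta}-\frac1{1/2+\eta}\big)_+$, so that $\vartheta^2\le-\vartheta'$. Test (10) with $\zeta^2\vartheta(\psi)$, where $\zeta$ is a cutoff between $Q_T$ and $Q_{2T}$. Young's inequality and (9) give
$$\int_{Q_T\cap\{\psi<1/4\}}\Big(\frac{|\nabla\psi|_\delta^2}{(\psi+\eta)^2}+\frac{|\nabla n|_\delta^2}{\psi+\eta}\Big)\le C_T\delta.$$
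Let $\chi$ be a fixed smooth function of $\log\psi/\log\eta$ that equals $1$ for $\psi\le\eta$ and $0$ for $\psi\ge\sqrt\eta$. Then
$$\frac1\delta\int_{Q_T}\big(|\nabla\chi|_\delta^2+\chi|\nabla n|_\delta^2\big)\le C_T\big(|\log\eta|^{-2}+\sqrt\eta\big).$$
Now (7) follows from (9), Cauchy–Schwarz, and the bound $|\operatorname{div}(\chi n)|\le\delta^{-1}|\nabla\chi|_\delta+C\chi|\nabla n|_\delta$.

Finally, let $\zeta(x)$ be a cutoff between $B_1$ and $B_2$, and put $J(t)=\int_{\Sigma_t}\chi\zeta$. By (12) and the coarea formula, the mean of $J$ over $|t|<\mu\delta$ is at least $c$. By the divergence theorem, its oscillation on that interval is at most $\int_{Q_2}|\operatorname{div}(\zeta\chi n)|$, which tends to $0$. This proves (8). ∎

**Lemma 5.** *For an extremal sequence, let $E_j'$ be superlevel sets of $u_j$ whose boundaries meet a fixed ball. Then $E_j'$ subconverges to a half-space.*

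*Proof.* By (7), the coarea formula and a diagonal choice, there are levels $|t_j|<\mu\delta$ such that
$$\int_{\Sigma_{t_j}\cap B_T}\big(|\nabla\chi|_\delta+\chi|\nabla n|_\delta\big)\to0\qquad\text{for every }T.$$
Push the measure $\chi\,\mathcal H^{N-1}|_{\Sigma_{t_j}}$ forward by $x\mapsto(x,n(x))$. By Lemma 1(b) and (8), these measures subconverge to a nonzero Radon measure $\mathfrak m$ on $\mathbb R^N\times S^{N-1}$.

Fix $\xi\in\mathbb R^N$ and $\varphi\in C_c^1(\mathbb R^N\times S^{N-1})$. Apply the divergence theorem on $\Sigma_{t_j}$ to the compactly supported tangent field $\chi\varphi(x,n)\xi^\top$. All terms in which $\chi$ or $n$ is differentiated tend to zero. Hence
$$\int\big(\xi-(\xi\cdot e)e\big)\cdot\nabla_x\varphi(x,e)\,d\mathfrak m(x,e)=0.$$
Thus $\mathfrak m$ is invariant under the flows $(x,e)\mapsto(x+\tau(\xi-(\xi\cdot e)e),e)$. Its support therefore contains a set $(x_*+e^\perp)\times\{e\}$.

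Pass to limits $E_{t_j}\to E$ and $E_j'\to E'$. These are nested perimeter minimizers with nonempty boundaries, and $\partial E\supset x_*+e^\perp$. By (T4), first $E$ and then $E'$ is a half-space. ∎

**Lemma 6.** *Fix $K_0$ and an extremal sequence. Suppose $E_{u(x)}$ is $K_0\delta$-flat in $B_\rho(x)$ whenever $x\in Q_R$, $s(x)>0$ and $0<\rho\le R$. Then, for large $j$, $u\in C^2(Q_2)$ and $|\nabla^2u|\le\mu/\delta$ on $Q_2$.*

*Proof.* It suffices to prove this along a subsequence. Constants may depend on $K_0$. Put $Z_T=B_T'\times(-T\delta,T\delta)$ for $T\ge1$.

*Step 1: a common direction.* Rotate so that the direction of flatness of $E_0$ in $B_1$ is $e_N$. Applying (5) along dyadic radii shows that
$$E_0\text{ is }C\delta(1+|\log\rho|)\text{-flat in }B_\rho\text{ in direction }e_N,\qquad 0<\rho\le R.\tag{13}$$
Each point of $Z_T$ is thus within $C_T\delta$ of $\{u=0\}\cap B_{2T}$. By (6), $Z_T\subset Q_{T'}$ for some $T'$ independent of $j$. In particular $s\le\mu$ and $|u|\le C_T\mu\delta$ on $Z_T$.

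Let $x\in Z_T$ with $s(x)>0$. By (13), $E_0$ is $C_T\delta$-flat in $B_1(x)$ in direction $e_N$. Apply (5) first to $E_0$ and $E_{u(x)}$ in this ball, and then along dyadic radii. This gives
$$E_{u(x)}\text{ is }C_T\delta(1+|\log\rho|)\text{-flat in }B_\rho(x)\text{ in direction }e_N,\qquad0<\rho\le R.\tag{14}$$

*Step 2: compactness.* Define $w(y)=u(y',\delta y_N)/(\mu\delta)$. On bounded sets, $w$ is uniformly bounded and $|\partial_Nw|\le1$.

Fix $\rho\le1$ and take $j$ large. Let $y$ range over a bounded set, with $\nabla w(y)\neq0$. By (14), every vertical line within distance $\rho/2$ of $y$ meets $\{w=w(y)\}$ at a height within $C\rho(1+|\log\rho|)$ of $y_N$. Hence
$$|w(z',y_N)-w(y)|\le C\rho(1+|\log\rho|)\qquad\text{for }|z'-y'|<\rho/2.$$
Any segment on which $w$ is not constant contains a point where $\nabla w\ne0$. So the same bound, doubled, holds for all $y$ in the bounded set. By Arzelà–Ascoli, $w$ subconverges locally uniformly to a continuous function $w_\infty$ on $\mathbb R^N$.

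*Step 3: the vertical derivative tends to $1$.* Let $\Sigma_t$ meet $Z_T$. By (14) with $\rho=8T$, Lemma 2(a) applies at scale $2T$, with $h=C_T\delta$ and $\omega=\delta^2$. It gives $\int_{\Sigma_t\cap Z_T}|n-e_N|^2\le C_T\delta^2$. Integrating over $|t|\le C_T\mu\delta$, we obtain
$$\frac1\delta\int_{Z_T\cap\{s\ge\mu/2\}}\frac{|n-e_N|^2}{\delta^2}\le C_T.\tag{15}$$
Every vector $\xi$ satisfies
$$|\xi'|+\delta|\xi_N|\le C\big(1+|n-e_N|/\delta\big)|\xi|_\delta.$$
By (7), (15) and Cauchy–Schwarz, the function $\tilde\chi(y)=\chi(y',\delta y_N)$ therefore has $\nabla\tilde\chi\to0$ in $L^1_{\rm loc}$. So $\tilde\chi$ subconverges in $L^1_{\rm loc}$ to a constant.

This constant is positive. Indeed, by (13) there is a fixed cutoff $\zeta(y)$ such that $\hat\zeta(x)=\zeta(x',x_N/\delta)$ equals $1$ on $\Sigma_0\cap B_2$. By (8) and (7),
$$c\le\int_{\Sigma_0}\hat\zeta\chi=-\int_{E_0}\operatorname{div}(\hat\zeta\chi n)\le o(1)+C\int_{\operatorname{spt}\zeta}\tilde\chi\,dy.$$

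Where $\chi>0$ we have $s/\mu\ge1-\sqrt\eta$. Together with (15), this shows that $\partial_Nw=(s/\mu)n_N\to1$ locally in measure. Consequently $w_\infty=y_N-\phi(y')$ for a continuous function $\phi$. By (13), $|\phi(y')|\le C|y'|(1+|\log|y'||)$.

*Step 4: the limit is linear.* On $\{\partial_Nw>0\}$, the function $w$ is smooth and solves $\operatorname{tr}(\nabla^2F_\delta(\nabla w)\nabla^2w)=0$, where
$$F_\delta(\xi)=\frac{F(\mu\delta\xi',\mu\xi_N)-\mu\xi_N}{\mu\delta^2}=\frac{|\xi'|^2}{\ell_\delta+\xi_N}+\frac{\ell_\delta^{\,p}}p,\qquad\ell_\delta=(\delta^2|\xi'|^2+\xi_N^2)^{1/2}.$$
On compact subsets of $\{\xi_N>0\}$, these integrands converge smoothly to
$$F_0(\xi)=\frac{|\xi'|^2}{2\xi_N}+\frac{\xi_N^p}p.$$
The Hessian of $F_0$ is positive definite, since its quadratic form is $z\mapsto\xi_N^{-1}|z'-z_N\xi'/\xi_N|^2+(p-1)\xi_N^{p-2}z_N^2$.

Suppose a smooth $\varphi(y')$ touches $\phi$ strictly from above at $y_0'$. Then $w-(y_N-\varphi(y')-y_N^4)$ has local minima at points tending to $(y'_0,0)$. At these points $\partial_Nw\to1$, so the equation holds there. In the limit it gives $\Delta\varphi(y_0')\ge0$. Touching from below is symmetric, so $\phi$ is harmonic. By its growth, $\phi$ is linear.

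Thus $w_\infty=\xi_0\cdot y$ with $(\xi_0)_N=1$. By (T2), on any fixed ball we eventually have $|\nabla^2w|\le1$, and hence $\nabla w\to\xi_0$ locally uniformly. It follows that $|\nabla^2u|\le\mu/\delta$ on each $Z_T$ for large $j$.

Finally, at $x=\pm3\delta e_N$ we have $s>0$ and $u=(\pm3+o(1))\mu\delta$. Applying (14) at these two points with $\rho=3$ shows that $Q_2\subset Z_T$ for a fixed $T$. ∎

## 5. The homogeneous estimate

We first restate Lemmas 5 and 6 quantitatively. Let $\varepsilon_0,\lambda$ be as in Lemma 3, and put $K_0=4/(\varepsilon_0\lambda)$. All constants in this section depend only on $N$ and $p$.

**(I)** *There is $\eta\in(0,\frac12)$ with the following property. If $s\le\eta$ on $B_r(z)$ and $s\le\mu$ on $Q_r^\mu(z)$, then either $s\le(1-\eta)\mu$ on $Q^\mu_{\eta r}(z)$, or every $E_t$ is $\varepsilon_0$-flat in $B_{\eta r}(x)$ for all $x\in\partial E_t\cap B_{\eta r}(z)$.*

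Otherwise, take counterexamples with $\eta\to0$. Rescale so that $\eta r=1$, and move the origin to a point where the first alternative fails. This gives an extremal sequence, and Lemma 5 contradicts the failure of the second alternative.

Suppose $s\le\eta$ on $B_1(z)$ and $s(z)>0$. Apply (I) successively with $r=\eta^i$ and $\mu=(1-\eta)^i$. The second alternative must occur at some $i$ with $(1-\eta)^i\ge s(z)$. With $\ell=\log\eta/\log(1-\eta)$, we obtain a radius $\rho_0\in[\eta\,s(z)^\ell,\eta]$ such that
$$\text{every }E_t\text{ is }\varepsilon_0\text{-flat in }B_{\rho_0}(x)\text{ for all }x\in\partial E_t\cap B_{\rho_0}(z).\tag{16}$$

**(II)** *There is $R\ge4$ with the following property. Suppose that:*

- *$s\le1/R$ on $B_{2Rr}(z)$;*
- *$s\le\mu$ on $Q_{Rr}^\mu(z)$, and $s(z)\ge(1-1/R)\mu$;*
- *$E_{u(x)}$ is $K_0\mu^\gamma$-flat in $B_\rho(x)$ whenever $x\in Q^\mu_{Rr}(z)$, $s(x)>0$ and $\rho\le Rr$.*

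*Then $|\nabla^2u|\le\mu^{1-\gamma}/r$ on $Q_{2r}^\mu(z)$.*

Indeed, counterexamples with $R\to\infty$, rescaled to $r=1$, would contradict Lemma 6.

**Proposition 7.** *There are $M\in(0,1)$ and $k>0$ such that every solution in $B_2$ with $s\le M/2$ and $s(0)>0$ satisfies $s(0)^k|\nabla^2u(0)|\le1$.*

*Proof.* Put $L=10/\varepsilon_0$. Fix $M\le\min\{\eta,1/R\}$ with $(2M)^\gamma\le\varepsilon_0^2$. Let $\theta>0$ be small; every smallness condition on $\theta$ below depends only on $N$ and $p$. To begin with, we require
$$L^\theta\le2,\qquad L^{\theta\gamma}\le2,\qquad\lambda^{\theta\gamma}\ge\tfrac12,\qquad(4R)^{-\theta}\ge1-1/R.$$

*Step 1: a stopping radius.* Set $\mu(\rho)=M\rho^\theta$ and $Q(\rho)=Q_\rho^{\mu(\rho)}(0)$. Let $r$ be the supremum of those $\rho\in(0,1]$ for which $\sup_{Q(\rho)}s>\mu(\rho)$. Then
$$(s(0)/M)^{1/\theta}\le r\le2^{-1/\theta},\qquad s\le\mu(\rho)\text{ on }Q(\rho)\quad\text{for }r<\rho\le1.\tag{17}$$
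There is also a point $z\in Q(r)$ with $s(z)>\mu(r/2)$.

Put $\mu=\mu(2Rr)$. For small $\theta$ we have $4Rr\le1$. Since $Q^\mu_{Rr}(z)\subset Q(2Rr)$, the first two hypotheses of (II) hold.

Let $\rho_0$ be given by (16). Because $r\le2^{-1/\theta}$, for small $\theta$ we have
$$\rho_0\ge\eta M^\ell(r/2)^{\theta\ell}\ge r^{1/2}\ge Rr.$$
Fix $x\in Q^\mu_{Rr}(z)$ with $s(x)>0$, and let $E=E_{u(x)}$. Then $E$ is $\varepsilon_0$-flat in $B_{\rho_0}(x)$.

*Step 2: the slope near $\partial E$.* For $\rho\le\rho_0$ put
$$h_*(\rho)=\varepsilon_0^{-1}\,\mu\big(L\max\{\rho,Rr\}\big)^\gamma .$$
Then $h_*(\rho)\le\varepsilon_0$ and $h_*(\lambda\rho)\ge h_*(\rho)/2$. We claim that the slope hypothesis of Lemma 3 holds in $B_\rho(x)$ whenever $h_*(\rho)\le h\le\varepsilon_0$.

Choose $\rho'\ge L\max\{\rho,Rr\}$ with $\mu(\rho')^\gamma=\varepsilon_0h$. If $\rho'\ge1$, then $s\le\mu(\rho')$ everywhere, and the claim holds.

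Otherwise let $y\in\partial E\cap B_\rho(x)$. Since $u(y)=u(x)$ and $x\in Q(2Rr)$, we have $y\in Q_{\rho'/2}^{\mu(\rho')}(0)$. Hence $Q^{\mu(\rho')}_{\rho'/2}(y)\subset Q(\rho')$. By (17) and (6), $s\le\mu(\rho')$ on the ball about $y$ of radius $\varepsilon_0h\rho'/2\ge5h\rho$. This proves the claim.

*Step 3: iteration.* Let $\rho_i=\lambda^i\rho_0$ and $h_i=\max\{2^{-i}\varepsilon_0,h_*(\rho_i)\}$, so that $h_{i+1}\ge h_i/2$. By Lemma 3 and induction, $E$ is $h_i$-flat in $B_{\rho_i}(x)$ for all $i$.

Given $\rho\le Rr$, choose $i$ with $\rho_{i+1}<\rho\le\rho_i$. Then $E$ is $(2h_{i+1}/\lambda)$-flat in $B_\rho(x)$. We have $h_*(\rho_{i+1})\le2\mu^\gamma/\varepsilon_0$. With $d=\log2/\log(1/\lambda)$, we also have
$$2^{-i-1}=(\rho_{i+1}/\rho_0)^d\le(Rr^{1/2})^d\le M^\gamma r^{\theta\gamma}\le\mu^\gamma$$
for small $\theta$, again because $r\le2^{-1/\theta}$. So $E$ is $K_0\mu^\gamma$-flat in $B_\rho(x)$. This is the last hypothesis of (II).

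Since $0\in Q_{2r}^\mu(z)$ and $s(0)\le\mu\le1$, statement (II) and (17) give
$$|\nabla^2u(0)|\le\mu^{1-\gamma}/r\le s(0)^{-\gamma-1/\theta}.\qquad∎$$

**Proposition 8.** *There is $\alpha_0=\alpha_0(N,p)>0$ such that every solution in $B_1$ with $s\le S$, where $S\ge1$, satisfies $[\nabla u]_{C^{0,\alpha_0}(B_{1/2})}\le CS$.*

*Proof.* We first prove a dichotomy for slopes that are not small. There is $\eta_1\in(0,\frac12)$ such that, if $\mu\ge M/2$ and $s\le\mu$ on $B_r$, then on $B_{r/4}$ either $s\le(1-\eta_1)\mu$ throughout or $|\nabla^2u|\le C\mu/r$ throughout.

Take $r=1$ and $w=u/\mu$. Suppose $\partial_ew(z)>1-\eta_1$ for some $z\in B_{1/4}$ and some unit vector $e$. Where $\partial_ew>\frac14$, this derivative solves the linearized equation, which is uniformly elliptic because $\mu\ge M/2$. Replace its coefficient matrix by $I$ elsewhere. Then $\Psi=\min\{1-\partial_ew,\frac12\}$ is a nonnegative supersolution in $B_1$.

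The weak Harnack inequality gives $\int_{B_{1/2}}\Psi\le C\eta_1$. Moreover $|\nabla w-e|^2\le8\Psi$, and $w$ is $1$-Lipschitz. So $\operatorname{osc}_{B_{1/2}}(w-e\cdot x)$ is small when $\eta_1$ is small, and (T2) proves the dichotomy.

Now fix $x\in B_{1/2}$ with $s(x)>0$. Apply the dichotomy on balls about $x$, with $r_i=4^{-i}/2$ and $\mu_i=(1-\eta_1)^iS$. Note that $1/r_i=2(S/\mu_i)^{d}$ for a constant $d$. Enlarge $k$ so that $k\ge d$.

Stop at the first $i$ for which either the Hessian bound occurs or $\mu_i<M/2$. At that index $s\le\mu_i$ on $B_{r_i}(x)$, and $\mu_i\ge M/4$. In the first case,
$$s(x)^k|\nabla^2u(x)|\le C\mu_i^{k+1}/r_i\le CS^{k+1}.$$
In the second case, Proposition 7 bounds the left side by $C/r_i\le CS^{k+1}$.

Thus the continuous field $|\nabla u|^k\nabla u$ has derivative bounded by $CS^{k+1}$ wherever it is nonzero in $B_{1/2}$. It is therefore Lipschitz on $B_{1/2}$ with that constant. Since $|\xi-\zeta|^{k+1}\le C\big||\xi|^k\xi-|\zeta|^k\zeta\big|$, the claim follows with $\alpha_0=1/(k+1)$. ∎

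## 6. Proof of Theorem B

*Reflection.* Near a boundary point, let $X(y')$ be a $C^{1,\kappa}$ parametrization of $\partial\Omega$. With a standard mollifier $\varrho_\tau$ on $\mathbb R^{N-1}$, define
$$\Phi(y)=X(y')-y_N\big((\nu\circ X)*\varrho_{y_N}\big)(y'),\qquad y_N\ge0.$$
The first derivatives of the last term are convolutions of $\nu\circ X$ with fixed smooth kernels at scale $y_N$. So $\Phi$ is a local $C^{1,\kappa}$ diffeomorphism up to $\{y_N=0\}$, and $\partial_N\Phi=-\nu$ there.

Put $J=|\det\nabla\Phi|$ and $W=(\nabla\Phi^T\nabla\Phi)^{-1/2}$. On $\{y_N=0\}$, the matrix $W$ commutes with the reflection $\mathcal R$ in that plane. Extend $J$, $u\circ\Phi$ and $\tilde g=J\,(g\circ\Phi)$ evenly, and set $W(\mathcal Ry)=\mathcal RW(y)\mathcal R$. Then $J$ and $W$ are $C^{0,\kappa}$ in a full ball.

By convexity, a Neumann solution minimizes its energy with no boundary constraint. Apply this on each half of the ball. The extended function, still called $u$, is then a local minimizer of
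$$\int\big(J\,F(W\nabla u)-\tilde gu\big).\tag{18}$$
At interior points the same holds with $J=1$ and $W=I$. It thus suffices to prove interior regularity for (18).

*Comparison.* For a small ball $B_r=B_r(x_0)$, put $\Theta(r)=r^{-N}\int_{B_r}(1+|\nabla u|^p)$ and $W_0=W(x_0)$. Let $w$ minimize $\int_{B_r}F(W_0\nabla w)$ with the boundary values of $u$. Then $r^{-N}\int_{B_r}|\nabla w|^p\le C\Theta(r)$. After a linear change of variables, (T1) and Proposition 8 apply to $w$. For $\tau\le\frac12$ they give
$$\sup_{B_{r/2}}|\nabla w|^p\le C\Theta(r),\qquad\big(\operatorname{osc}_{B_{\tau r}}\nabla w\big)^p\le C\tau^{\alpha_0p}\Theta(r).$$

Let $2d=\min\{\kappa,1-N/m\}$. By Sobolev's inequality,
$$\Big|\int_{B_r}\tilde g(u-w)\Big|\le Cr^{1-N/m}\int_{B_r}|\nabla u-\nabla w|.$$
The minimality of $u$ and the Hölder continuity of $J$ and $W$ now give
$$r^{-N}\int_{B_r}\big(F(W_0\nabla u)-F(W_0\nabla w)\big)\le Cr^{2d}\Theta(r).$$
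By convexity and the equation for $w$, this integral is at least $c\int_{B_r}(|\nabla u|+|\nabla w|)^{p-2}|\nabla u-\nabla w|^2$. Using Hölder's inequality when $p<2$, we conclude that
$$r^{-N}\int_{B_r}|\nabla u-\nabla w|^p\le Cr^d\Theta(r).$$

*Iteration.* It follows that $\Theta(\tau r)\le C(1+\tau^{-N}r^d)\Theta(r)$, with $C$ independent of $\tau$. Given $\varepsilon>0$, choose $\tau$ with $2C\le\tau^{-\varepsilon}$ and iterate over radii with $r^d\le\tau^N$. This gives $\Theta(r)\le C_\varepsilon r^{-\varepsilon}$, locally uniformly in $x_0$. Therefore
$$\inf_\xi\,(\tau r)^{-N}\int_{B_{\tau r}}|\nabla u-\xi|^p\le C_\varepsilon\big(\tau^{\alpha_0p}+\tau^{-N}r^d\big)r^{-\varepsilon}\qquad\text{for all }\tau\le\tfrac12 .$$
Take $\tau=r^{d/(2N)}$ and $\varepsilon$ small. The right side is then bounded by a constant times a positive power of $\tau r$. Campanato's criterion completes the proof. ∎

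## 7. Proof of Theorem A

### Part 1

The condition $p>3N/(N+4)$ is equivalent to
$$\Big(\frac1p-\frac1N\Big)+\Big(\frac1{\bar p}-\frac1N\Big)<1.$$
So there are conjugate exponents $\ell,\ell'\in(1,\infty)$ for which the embeddings $W^{1,\bar p}\subset L^\ell$ and $W^{1,p}\subset L^{\ell'}$ are compact. Let $\mathcal X$ be the space of mean-zero functions in $L^\ell(\Omega)$.

For $g\in\mathcal X$, let $u=\mathcal S(g)$ be the unique minimizer of $\int_\Omega(F(\nabla u)-gu)$ with $a\int u=\langle f,1\rangle$. It solves (2) with the Neumann condition. The map $\mathcal S:\mathcal X\to W^{1,p}$ is bounded on bounded sets. It is continuous because, by monotonicity,
$$\int(|\nabla u_1|+|\nabla u_2|)^{p-2}|\nabla u_1-\nabla u_2|^2\le C\|g_1-g_2\|_\ell\,\|\nabla u_1-\nabla u_2\|_p.$$

Fix $\tau\in(0,1)$. Let $\mathcal T(g)$ be the mean-zero solution $v\in H^1(\Omega)$ of
$$\int(D(\nabla u)+\tau I)\nabla v\cdot\nabla\varphi=\langle f-au,\varphi\rangle\quad\text{for all }\varphi\in H^1(\Omega),\qquad u=\mathcal S(g).\tag{19}$$
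The map $\mathcal T:\mathcal X\to\mathcal X$ is continuous and compact. If $v=t\mathcal T(v)$ with $0\le t\le1$, testing the two equations with $v$ and $u$ gives
$$\int\frac{|\nabla v|^2}{1+q|\nabla u|}+\tau\int|\nabla v|^2+ta\int|\nabla u|^p\le t\langle f,v\rangle\le C\|\nabla v\|_{\bar p}.\tag{20}$$
Since $\bar p<2$, this bounds $v$ independently of $t$. The Leray–Schauder theorem gives a fixed point $v_\tau$. Set $u_\tau=\mathcal S(v_\tau)$.

By Young's inequality,
$$|\nabla v|^{\bar p}\le\frac{|\nabla v|^2}{1+q|\nabla u|}+(1+q|\nabla u|)^p.$$
So (20) with $t=1$ gives $\|\nabla v_\tau\|_{\bar p}^{\bar p}\le C(1+\|\nabla v_\tau\|_{\bar p})$. As $\bar p>1$, the family $v_\tau$ is bounded in $W^{1,\bar p}$.

Along a sequence $\tau\to0$, we have $v_\tau\to v$ weakly in $W^{1,\bar p}$ and strongly in $\mathcal X$. Hence $u_\tau\to u=\mathcal S(v)$ strongly in $W^{1,p}$, and $D(\nabla u_\tau)\to D(\nabla u)$ in every $L^\rho$ with $\rho<\infty$. Passing to the limit in (19) shows that $(u,v)$ solves (1).

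### Part 2

For $N=2$, every weak solution has $v\in W^{1,\bar p}\subset L^{2p}$, and $2p>2$. Theorem B gives $u\in C^{1,\alpha}(\overline\Omega)$. The matrix $D(\nabla u)$ is then Hölder continuous and uniformly elliptic.

Suppose $f\in L^m$ with $m>N$. By linear Schauder theory, the conormal problem with this matrix and the mean-zero datum $f-au$ has a solution $\tilde v\in C^{1,\alpha'}(\overline\Omega)$. Likewise, for each smooth mean-zero datum $\varphi$, it has a solution $z\in C^1(\overline\Omega)$. This $z$ is an admissible test function, so
$$\int\varphi\,(v-\tilde v)=\int D(\nabla u)\nabla z\cdot\nabla(v-\tilde v)=0.$$
Thus $v-\tilde v$ is constant, and $v\in C^{1,\alpha'}(\overline\Omega)$.

### Part 3

It suffices to bound $v_\tau$ in $L^d$ for some $d>N$, uniformly in $\tau$. Theorem B and the argument just given then apply to the limit.

Suppose $\nabla u_\tau$ is bounded in $L^{1/\theta}$ for some $0<\theta\le1/p$. This is true for $\theta=1/p$. By Sobolev's inequality, $f-au_\tau$ is bounded in $L^{1/\theta'}$, where $\theta'=\max\{\theta-\frac1N,\frac1N\}$.

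Let $b(k)=|\{v_\tau>k\}|$. There is $k_0$, independent of $\tau$, with $b(k)\le|\Omega|/2$ for $k\ge k_0$. For such $k$, test (19) with $\varphi=\min\{(v_\tau-k)_+,k\}$. The Sobolev–Poincaré, Cauchy–Schwarz and Hölder inequalities give
$$k^2b(2k)^{2-2/N}\le C\|\nabla\varphi\|_1^2\le Ck\int_{\{v_\tau>k\}}(1+q|\nabla u_\tau|)\int_{\{v_\tau>k\}}|f-au_\tau|\le Ck\,b(k)^{2-\theta-\theta'}.$$
So a bound $b(k)\le Ck^{-j}$ implies the same kind of bound with $j$ replaced by
$$\frac{1+j(2-\theta-\theta')}{2-2/N}.$$
Iterate finitely many times from $j=0$, and argue in the same way for $-v_\tau$. This shows that
$$v_\tau\text{ is bounded in }L^d\text{ for every finite }d\text{ with }\frac1d>\theta+\theta'-\frac2N.\tag{21}$$
If $\theta<2/N$, then (21) allows $d>N$, and we are done.

Suppose instead that $\theta\ge2/N$. Then $\theta+\theta'-\frac2N=2\theta-\frac3N$, which lies in $[\frac1N,1)$. In the charts of Section 6, the Euler equation of (18) for $u_\tau$ has the form in (T5), with $A=J^{2/p}W^2$. Its field $V$ is the sum of two terms. One is bounded and comes from the $1$-Laplacian. The other is the gradient of a Newtonian potential of the reflected datum $J\,(v_\tau\circ\Phi)$. By (21), $V$ is bounded in $L^{d_*}$ whenever $1/d_*>2\theta-4/N$.

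The hypothesis on $p$ allows us to fix $\varepsilon\in(0,1/N]$ with
$$(p-1)\varepsilon<\frac4N-\frac{(3-p)_+}p.$$
Since $\theta\le1/p$, this gives $(p-1)(\theta-\varepsilon)>2\theta-4/N$. Also $u_\tau$ is bounded in $L^{1/(\theta-\varepsilon)}$ by Sobolev's inequality. By (T5) and a finite covering of $\overline\Omega$, the gradient $\nabla u_\tau$ is bounded in $L^{1/(\theta-\varepsilon)}(\Omega)$.

The step $\varepsilon$ does not depend on $\theta$, so after finitely many steps we reach $\theta<2/N$. ∎
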